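\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\partial}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Rn}{\mathbb R^n_+}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Conformal Deformation to Constant Scalar Curvature and Constant Boundary Mean Curvature in the Full Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The solution of the Yamabe problem on a closed manifold rests on a strict comparison with the round sphere; see \cite{LP}. When there is a boundary, every geodesic ball in a space form can serve as the model, and each one leads to a different comparison problem.

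Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge3$ with nonempty boundary. Write $R_g$ for the scalar curvature and $H_g$ for the sum of the principal curvatures of $\de M$, so that $H=n-1$ for the unit ball $B^n$. With $c_n=\frac{4(n-1)}{n-2}$, set
\begin{gather*}
E_g(u)=\int_M\big(c_n|\nabla u|^2+R_gu^2\big)+2\int_{\de M}H_gu^2,\\
\cV_g(u)=\int_M|u|^{\frac{2n}{n-2}},\qquad \cA_g(u)=\int_{\de M}|u|^{\frac{2(n-1)}{n-2}}.
\end{gather*}
For $u>0$ these are the total curvature, the volume and the boundary area of $u^{\frac4{n-2}}g$.

Escobar \cite{Es92a} introduced $\cQ(M)=\inf E_g/\cA_g^{\frac{n-2}{n-1}}$ in order to find scalar flat metrics with constant mean curvature. The inequality $\cQ(M)<\cQ(B^n)$ was proved in many cases in \cite{Es92a,Ma05,Ma07,Al}. S.~Chen \cite{Chen} treated umbilic boundaries in dimension $n\ge6$, assuming that the Weyl tensor does not vanish to high order at some boundary point, or else that a certain mass is positive. With the positive mass theorem in all dimensions \cite{BW,KWW,ABL}, these works give the inequality whenever $M$ is not conformal to $B^n$. Solutions which need not be minimizers were found without that theorem by Mayer and Ndiaye \cite{MN17}. Similar comparisons are known for the hemisphere \cite{Es92,BC} and for smaller spherical caps \cite{CS}.

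Han and Li \cite{HL99} conjectured that if $\cQ(M)>0$, there is a conformal metric with scalar curvature one and \emph{any} prescribed constant mean curvature. By \cite{HL99,HL00} and the work of X.~Chen, Ruan and Sun \cite{CRS}, this holds except possibly when $n\ge8$, the boundary is umbilic, and the Weyl tensor vanishes on $\de M$ but not on $M$. The positive mass theorem does not settle this case, because the sign of a local quadratic form is also needed. In their study of compactness, Gong, Kim, Musso and Wei \cite{GKMW} determine this sign for all mean curvatures when $n\le8$, and for restricted mean curvatures in some dimensions up to $21$. A topological approach to the remaining cases was announced in \cite{MN15}; we are not aware that it has appeared. For negative scalar curvature and $\cQ(M)>0$, a priori estimates are known when $n=3$ or $M$ is locally conformally flat with umbilic boundary \cite{AW}.

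We prove the comparison with all the models, in every dimension. For $V>0$ and $A\ge0$ define the conformal invariant
$$\cY(M;V,A)=\inf\{E_g(u):u\in H^1(M),\ \cV_g(u)=V,\ \cA_g(u)=A\}.$$

\begin{thm}\label{t:1}
Suppose that $(M,g)$ is not conformally equivalent to $B^n$. Then
$$\cY(M;V,A)<\cY(B^n;V,A)\qquad\text{for all }V,A>0,$$
and $\cY(M;V,A)$ is attained by a smooth positive function. In particular, there is a conformal metric with volume $V$, boundary area $A$, constant scalar curvature and constant mean curvature.
\end{thm}

The single pair $(V,A)=(|B^n|,|\de B^n|)$ gives $\cQ(M)<\cQ(B^n)$, the inequality of \cite{Chen}.

Call $(K,\kappa)\in\mathbb R^2$ \emph{admissible} if $K>0$, or if $K\le0$ and $\kappa>\sqrt{-K}$.

\begin{thm}\label{t:2}
Suppose that $\cQ(M)>0$. For every admissible $(K,\kappa)$ there is a metric $\tilde g$ conformal to $g$ with
$$R_{\tilde g}=n(n-1)K,\qquad H_{\tilde g}=(n-1)\kappa.$$
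\end{thm}

The case $K>0$ is the Han--Li conjecture. The range is optimal, since no other pair occurs on $B^n$; see (B) below. The positive mass theorem is needed only when $g$ is conformally flat to order $[\frac{n-2}2]$ at every boundary point, in the sense of Section~\ref{s:est}. For non-spin manifolds of high dimension it is taken from the preprints \cite{BW,KWW}.

Let us describe the proof. As in Brendle \cite{Br} and S.~Chen \cite{Chen}, we add a correction to a concentrated model solution. Our correction solves the linearized scalar and mean curvature equations, as in \cite{GKMW}. The main point is that the resulting second variation is negative for every model. We show this by moving the concentric spheres of the model so that they have constant mean curvature to first order. The second variation then becomes minus a sum of nonnegative terms, with no boundary term (Proposition~\ref{p:squares}). This choice of gauge is familiar in cosmological perturbation theory \cite{Ba}, and Gong and Wei \cite{GW} decompose tensors along concentric spheres to study another functional on spherical caps. For $K<0$ we also need a compactness theorem, which is proved in the Appendix.

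Throughout, $m=n-1$ and $d=[\frac{n-2}2]$. The outer unit normal is $\nu$, and $L_g=-c_n\Delta_g+R_g$, $\mathcal B_g=c_n\de_\nu+2H_g$. We write $\cD W$ for the trace-free part of the Lie derivative of the metric along $W$. Viewed as an endomorphism, it depends only on the conformal class. The index $a$ runs from $1$ to $m$, and $\Rn=\{x_n\ge0\}$.

\section{Background}

Fix an admissible pair. Let $(\Omega,\bar g)$ be the geodesic ball of curvature $K$ whose boundary has principal curvatures $\kappa$. Thus $\bar g=dr^2+s(r)^2g_{S^m}$ for $r\le r_0$, where $s''=-Ks$, $s(0)=0$, $s'(0)=1$. The function $k=s'/s$ satisfies
\begin{equation}\label{e:k}
k^2+K=-k'=s^{-2},\qquad k(r_0)=\kappa.
\end{equation}
For $\ep>0$ put
$$v_\ep(x)=\Big(\frac{\ep}{|x+\frac12\kappa\ep e_n|^2+\frac14K\ep^2}\Big)^{\frac{n-2}2}\simeq\ep^{\frac{n-2}2}(\ep+|x|)^{2-n},\qquad x\in\Rn.$$
Then $(\Rn,v_\ep^{\frac4{n-2}}dx^2)$ is isometric to $\Omega\setminus\{o\}$, where $o\in\de\Omega$ is a fixed point. The distance $\rho$ from $o$ is comparable to $\ep/(\ep+|x|)$. Define
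$$I_g=E_g-m(m-1)K\cV_g-2(m-1)\kappa\cA_g,\qquad F(g)=I_g(1),\qquad S=F(\bar g).$$
Positive critical points of $I_g$ solve
\begin{equation}\label{e:pde}
L_gu=nmKu^{\frac{n+2}{n-2}}\ \text{ in }M,\qquad \mathcal B_gu=2m\kappa u^{\frac n{n-2}}\ \text{ on }\de M,
\end{equation}
and give the metrics of Theorem~\ref{t:2}. The condition $\cQ(M)>0$ means that $E_g$ is positive definite on $H^1(M)$. We use the following known results.

\medskip\noindent
(A) (Carlen--Loss \cite{CL}; see also \cite{MaN}.) For $V,A>0$ there is an admissible pair with $|\Omega|=V$, $|\de\Omega|=A$ and $\cY(B^n;V,A)=E_{\bar g}(1)$. The function $\cY(B^n;V,A)$ is continuous for $V>0$, $A\ge0$. At $A=0$ it is $V^{\frac{n-2}n}$ times the Yamabe constant of $S^n$.

\medskip\noindent
(B) For any real $K,\kappa$, a nonzero nonnegative $H^1$ solution of (\ref{e:pde}) is smooth and positive \cite{Ch}. On $B^n$ such a solution exists only for admissible pairs. Transferred to $\Rn$, it is a horizontal translate of some $v_\ep$ \cite{Es90,CSF}.

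\medskip\noindent
(C) Let $\cQ(M)>0$. Problem (\ref{e:pde}) has a positive solution if $K=0$, $\kappa>0$ and $\cQ(M)<\cQ(B^n)$ \cite{Es92a}. It also has one if $K>0$ and $\max_{t\ge0}I_g(tu)<S$ for some $u>0$; see \cite[Lemma 1.2]{HL99} and \cite[Lemma 2.1]{CRS}.

\medskip\noindent
(D) Let $\hat g$ be a metric on a connected manifold which, outside a compact set, is the exterior of a half-ball in $\Rn$. Suppose that $\de^l(\hat g_{ik}-\delta_{ik})=O(|y|^{-\mu-l})$ for all $l$, where $\mu>\frac{n-2}2$, and that $\hat g_{an}=0$ on $y_n=0$. If $R_{\hat g}$ and $H_{\hat g}$ vanish near infinity, the mass
$$\mathfrak m(\hat g)=\lim_{t\to\infty}\int_{|y|=t,\ y_n>0}\sum_{i,k}(\de_k\hat g_{ik}-\de_i\hat g_{kk})\frac{y_i}{|y|}$$
exists. If they vanish everywhere, then $\mathfrak m(\hat g)>0$ unless the manifold is isometric to $\Rn$. This is reduced in \cite{ABL} to the positive mass theorem without boundary, proved in all dimensions in \cite{BW,KWW}; see also the statement in \cite{GKMW}.

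\medskip
On $\Omega$, the first variation of $F$ in the direction $T$ is
$$-\int_\Omega\big\langle\mathrm{Ric}-\tfrac12(R-m(m-1)K)g,T\big\rangle-\int_{\de\Omega}\big\langle\mathrm{II}-(H-(m-1)\kappa)g,T|_{T\de\Omega}\big\rangle.$$
It vanishes at $\bar g$. Hence $F(g_t)=S+t^2F_2(T)+o(t^2)$ for every smooth path with $g_0=\bar g$ and $\dot g_0=T$, where $F_2$ is a quadratic form. By diffeomorphism invariance, $F_2(T+\mathcal L_X\bar g)=F_2(T)$ if $X$ is tangent to $\de\Omega$.

Call a smooth symmetric endomorphism field $h$ on $\Omega$ \emph{normalized} if $\tr h=0$ and $\nu$ is an eigenvector of $h$ along $\de\Omega$. Put $g_h=\bar g(e^h\cdot,\cdot)$ and
$$b(\phi,\varphi)=\int_\Omega\big(\langle\nabla\phi,\nabla\varphi\rangle-nK\phi\varphi\big)-\kappa\int_{\de\Omega}\phi\varphi.$$

\begin{prop}\label{p:exp}
Let $h$ be normalized and $\mathcal N=\|h\|_{H^1}+\|\phi\|_{H^1}$. As $\|h\|_{L^\infty}+\|\nabla h\|_{L^n}+\|\phi\|_{H^1}\to0$,
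\begin{align*}
I_{g_h}(1+\phi)&=S+q(h,\phi)+o(\mathcal N^2),\\
(\cV_{g_h},\cA_{g_h})(1+\phi)&=(|\Omega|,|\de\Omega|)+\ell(h,\phi)+O(\mathcal N^2).
\end{align*}
Here $q(h,\phi)=F_2(h+\frac4{n-2}\phi\bar g)$, and $\ell(h,\phi)$ is the first variation of volume and area in the same direction. Both extend continuously to $H^1$, and
\begin{equation}\label{e:q}
q(h,\phi)=q(h,0)+c_nb(\phi,\phi)-2\int_\Omega\langle\dv h,\nabla\phi\rangle+2\kappa\int_{\de\Omega}h_{\nu\nu}\phi.
\end{equation}
\end{prop}

\begin{proof}
Write $g=g_h$ and $z=|dr|_g^2$. Derivatives and integrals refer to $\bar g$. The two metrics have the same volume form, so
$$R_g=mK\tr e^{-h}-\nabla_i\nabla_kg^{ik}+\mathcal R,$$
where $\mathcal R$ is quadratic in $\nabla h$ with coefficients smooth in $h$. On $\de\Omega$ the area element is multiplied by $\sqrt z$, and $H_g=\nabla_i(z^{-1/2}g^{ik}\de_kr)$. With $z^\top=\tr e^{-h}-z$, the boundary condition on $h$ gives
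$$\sqrt z\,H_g=\nu_i\nabla_kg^{ik}+\kappa z^\top-\tfrac12\de_rz,\qquad \nu_i\nabla_kg^{ik}=\de_rz+\kappa(mz-z^\top).$$
An integration by parts now yields
\begin{equation}\label{e:first}
\begin{split}
E_g(u)={}&\int_\Omega\Big(c_ng^{ik}\de_iu\,\de_ku+\nabla_kg^{ik}\de_i(u^2)+(mK\tr e^{-h}+\mathcal R)u^2\Big)\\
&+\kappa\int_{\de\Omega}(mz+z^\top)u^2.
\end{split}
\end{equation}
Put $u=1+\phi$ and expand $I_g(u)$. The linear terms cancel, and the quadratic terms are bounded on $H^1$ and satisfy (\ref{e:q}). The functionals $\cV_{\bar g}$ and $\cA_{\bar g}$ are $C^2$ on $H^1$, so it remains to bound the higher terms that involve $h$. With $h_*=|h|+|\nabla h|$, they are at most a constant times
\begin{align*}
&\int_\Omega\Big(|h|(h_*^2+|\nabla\phi|^2)+h_*|\phi|(h_*+|\nabla\phi|+h_*|\phi|)\Big)\\
&\qquad+\int_{\de\Omega}|h|\big(|h|^2+\phi^2+|\phi|^{\frac{2m}{n-2}}\big).
\end{align*}
This is $o(\mathcal N^2)$, since $\|h_*\phi\|_{L^2}\le C\|h_*\|_{L^n}\|\phi\|_{H^1}$. The same bounds give the second expansion.
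\end{proof}

\section{Construction}

In this section $n\ge4$. We construct the correction term and then compute its energy.

\begin{lemma}\label{l:psi}
For each normalized $h$ there is a smooth function $\psi$ with
\begin{equation}\label{e:psi}
q(h,\psi+\phi)=q(h,\psi)+c_nb(\phi,\phi)\qquad\text{for all }\phi\in H^1(\Omega),
\end{equation}
and $\|\psi\|_{H^1}\le C\|h\|_{H^1}$, $\|\psi\|_{W^{1,m}}\le C\|h\|_{W^{1,m}}$. In the direction $T=h+\frac4{n-2}\psi\bar g$, the first variations of the scalar curvature and of the boundary mean curvature vanish.
\end{lemma}

\begin{proof}
By (\ref{e:q}), we have to solve the Robin problem
\begin{equation}\label{e:robin}
c_nb(\psi,\phi)=\int_\Omega\langle\dv h,\nabla\phi\rangle-\kappa\int_{\de\Omega}h_{\nu\nu}\phi\qquad\text{for all }\phi.
\end{equation}
Expand an element of $\ker b$ in spherical harmonics. Its radial part is a multiple of $s'$, and is zero because $s''-\kappa s'=-1/s$ at $r_0$. A component $s(r)y(r)Z$ with $-\Delta_{S^m}Z=\Lambda Z$, $\Lambda\ge m$, satisfies
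$$(s^{m+2}y')'=(\Lambda-m)s^my,\qquad y'(r_0)=0.$$
Multiplying by $y$ and integrating, we see that $\ker b$ consists of the functions $\phi=sZ$ with $\Lambda=m$. These satisfy $\nabla^2\phi=-K\phi\bar g$ and $\de_\nu\phi=\kappa\phi$, so the right side of (\ref{e:robin}) vanishes for them. Thus there is a solution orthogonal to $\ker b$, and the standard estimates for the Neumann problem give the bounds.

For any metric $g$,
$$\frac d{dt}\Big|_{t=0}F(e^{2t\phi}g)=(n-2)\Big(\int_\Omega(R_g-nmK)\phi+2\int_{\de\Omega}(H_g-m\kappa)\phi\Big).$$
By (\ref{e:psi}), the derivative of this expression at $\bar g$ in the direction $T$ is zero for all $\phi$. This proves the last assertion.
\end{proof}

Let $\Sigma_r$ be the sphere of radius $r$ in $\Omega$, with metric $\gamma$ and connection $D$. The operator $J=-\Delta_\gamma-ms^{-2}$ vanishes exactly on the harmonics of degree one, and is positive on those of higher degree. A symmetric two-tensor can be written as
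\begin{equation}\label{e:dec}
2\alpha\,dr^2+dr\otimes\beta+\beta\otimes dr+2f\gamma+\tau,
\end{equation}
where $\beta$ and $\tau$ are tangential and $\tau$ is trace-free. On each sphere we identify one-forms with vector fields by $\gamma$.

\begin{prop}\label{p:squares}
Let $T$ be as in Lemma~\ref{l:psi}. There is a vector field $X$, smooth away from the center and tangent to $\de\Omega$, such that the components of $T+\mathcal L_X\bar g$ satisfy
$$\dv_\gamma\tau=0,\qquad f=f_1+f_2,\qquad \alpha=\alpha_1-(m-1)f_2.$$
Here, on each sphere, $\alpha_1$ and $f_1$ have degree one and $f_2$ contains only degrees at least two. Moreover $\ell(h,\psi)=0$, and
\begin{equation}\label{e:squares}
\begin{split}
q(h,\psi)={}&-m(m-1)\int_\Omega f_2Jf_2\\
&-\frac14\int_\Omega\big(|\cD_\gamma\beta|^2+|\nabla_r\tau|^2+|D\tau|^2+2s^{-2}|\tau|^2\big).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a formula for $F_2$.} Let $g$ be a metric equal to $\bar g$ near the center, and put $N=|dr|_g^{-1}$. Let $R_\Sigma$, $H$ and $\mathrm{II}^\circ$ be the scalar curvature, mean curvature and trace-free second fundamental form of $\Sigma_r$ for $g$. The Gauss and Riccati equations give
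$$R_g=R_\Sigma+\tfrac{m-1}mH^2-|\mathrm{II}^\circ|^2-2\dv_g(H\nu)-2N^{-1}\Delta_\Sigma N.$$
On integration the last term drops out, and the divergence cancels the term $2\int_{\de\Omega}H$ in $F$. Now write
$$\tfrac{m-1}mH^2=\tfrac{m-1}m(H-mk)^2+2(m-1)kH-m(m-1)k^2.$$
Since $\int_{\Sigma_r}NH=\frac d{dr}|\Sigma_r|$, we may integrate the middle term by parts in $r$. By (\ref{e:k}), the boundary contribution cancels the area term in $F$, and we obtain
\begin{equation}\label{e:adm}
\begin{split}
F(g)=\int_0^{r_0}\!\!\int_{\Sigma_r}\Big[&R_\Sigma-\frac{(m-1)(m-2)}{s^2}+(N-1)\Big(R_\Sigma-\frac{m(m-1)}{s^2}\Big)\\
&+N\Big(\frac{m-1}m(H-mk)^2-|\mathrm{II}^\circ|^2\Big)\Big]\,dr.
\end{split}
\end{equation}
The inner integral uses the area element of $g$.

Consider a variation (\ref{e:dec}) of $\bar g$ with $\dv_\gamma\tau=0$. Then $\dot N=\alpha$ and
$$\dot R_\Sigma=2(m-1)Jf,\quad \dot H=mf'-mk\alpha-\dv_\gamma\beta,\quad \dot{\mathrm{II}}^\circ=\tfrac12(\nabla_r\tau-\cD_\gamma\beta).$$
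The formula for $\dot H$ holds for any $\tau$. Linearizing the formula for $R_g$ gives
\begin{equation}\label{e:Rdot}
\dot R=2J\big(\alpha+(m-1)f\big)-2s^{-n}\de_r(s^n\dot H).
\end{equation}
The first two terms in (\ref{e:adm}) form an Einstein--Hilbert functional on the closed manifold $\Sigma_r$, and $\gamma$ is a critical point of it. Its second order Taylor coefficient in the direction $2f\gamma+\tau$ is
$$\int_{\Sigma_r}\Big((m-1)(m-2)fJf-\tfrac14|D\tau|^2-\tfrac12s^{-2}|\tau|^2\Big);$$
see \cite[Chapter 4.G]{Be}. The tensor $\nabla_r\tau=s^2\de_r(s^{-2}\tau)$ is trace-free and divergence-free on $\Sigma_r$, hence $L^2$-orthogonal to $\cD_\gamma\beta$. So, if the variation vanishes near the center,
\begin{equation}\label{e:F2}
\begin{split}
F_2={}&(m-1)\int_\Omega\Big(\big((m-2)f+2\alpha\big)Jf+\frac1m\dot H^2\Big)\\
&-\frac14\int_\Omega\big(|\cD_\gamma\beta|^2+|\nabla_r\tau|^2+|D\tau|^2+2s^{-2}|\tau|^2\big).
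\end{split}
\end{equation}

\emph{Step 2: the choice of $X$.} For a function $y$ and a field $\xi$ tangent to the spheres, the Lie derivative of $\bar g$ along $y\de_r+\xi$ has components
\begin{equation}\label{e:lie}
\alpha=y',\qquad\beta=Dy+\de_r\xi,\qquad f=ky+\tfrac1m\dv_\gamma\xi,\qquad\tau=\cD_\gamma\xi.
\end{equation}
Adding it to $T$ leaves $\dot R$ unchanged and changes $\dot H$ by $Jy$. By the York decomposition on each sphere, there is a unique $\xi$, orthogonal to the conformal Killing fields, which makes $\tau$ divergence-free.

Since $\dot R=0$, equation (\ref{e:Rdot}) shows that the degree one part of $s^n\dot H$ does not depend on $r$. It vanishes at $r_0$, and therefore everywhere. We can thus solve $Jy=-\dot H$ with $y\perp\ker J$ on every sphere, and $y=0$ on $\de\Omega$. Put $X=y\de_r+\xi$. For $T+\mathcal L_X\bar g$ we have
\begin{equation}\label{e:gauge}
\dot H=0,\qquad J\big(\alpha+(m-1)f\big)=0\qquad\text{for }0<r\le r_0.
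\end{equation}

As $T$ is smooth, $y/s$ and $\xi$ are smooth on $[0,r_0]\times S^m$. Hence $|\nabla^lX|\le C_lr^{1-l}$. Because $n\ge3$, cutting off near the center approximates $X$ in $H^2$ and $T+\mathcal L_X\bar g$ in $H^1$. In the interior, $F_2$ is the integral of a quadratic expression in the tensor and its first derivatives. Therefore $F_2(T+\mathcal L_X\bar g)=F_2(T)$, and (\ref{e:F2}) applies to this tensor.

\emph{Step 3.} By (\ref{e:gauge}), the spherical means satisfy $\bar\alpha=-(m-1)\bar f$ and $\bar f'=k\bar\alpha$. So $\bar f$ is a multiple of $s^{1-m}$. It is bounded, whence $\bar f=\bar\alpha=0$. It follows that volume and area are stationary, that is, $\ell(h,\psi)=0$. By (\ref{e:gauge}) again, $\alpha$ and $f$ have the stated form. Substituting in (\ref{e:F2}) gives (\ref{e:squares}).
\end{proof}

\begin{prop}\label{p:coer}
Let $\Omega'=\{r_0/2\le r\le r_0\}$. There is $c>0$ such that every normalized $h$ satisfies
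$$q(h,\psi)\le-c\int_{\Omega'}\rho^{-2}|h-\cD W|^2$$
for some smooth vector field $W$ on $\Omega'$ tangent to $\de\Omega$.
\end{prop}

\begin{proof}
On each sphere write $\beta=\beta_1+\beta_2$, where $\beta_1$ is the $L^2$ projection to the conformal Killing fields. Then $T+\mathcal L_X\bar g=T_1+T_2$, where $T_1$ has components $(\alpha_1,\beta_1,f_1,0)$. By ellipticity of $J$ and $\cD_\gamma$, the integral over $\Sigma_r$ in (\ref{e:squares}) controls the squared $H^1(\Sigma_r)$ norms of $f_2$, $\beta_2$ and $\tau$. On $\Omega'$ the angular distance from $o$ is at most $C\rho$. Hardy's inequality on $S^m$, valid as $m\ge3$, gives
$$\int_{\Omega'}\rho^{-2}|T_2|^2\le-Cq(h,\psi).$$

Next consider
$$y'-ky-\tfrac1m\dv_\gamma\xi=\alpha_1-f_1,\qquad\de_r\xi+Dy=\beta_1.$$
This is a linear ordinary differential equation in the finite dimensional space of pairs consisting of a harmonic $y$ of degree one and a conformal Killing field $\xi$. Solve it with zero data at $r_0$, and put $Y=y\de_r+\xi$. By (\ref{e:lie}), $T_1-\mathcal L_Y\bar g$ is pure trace. So for $W=Y-X$, the tensor $h-\cD W$ is the trace-free part of $T_2$.
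\end{proof}

\section{Main estimates}\label{s:est}

In this section $n\ge3$ and $M$ is not conformal to $B^n$. Fix $p\in\de M$. Call a boundary chart centered at $p$ \emph{adapted} if a conformal multiple of $g$ has matrix $e^{h(x)}$, with $\tr h=0$, $h(0)=0$, and $h_{an}=0$ on $x_n=0$. Fermi coordinates are adapted. Let $j\le d+1$ be the largest integer such that $h=O(|x|^j)$ in some adapted chart. If $j=d+1$, we say that $g$ is conformally flat to order $d$ at $p$. Fix a chart that realizes $j$, and change $g$ conformally so that $g=e^h$ near $p$.

\begin{lemma}\label{l:korn}
Suppose that $j\le d$. Let $P$ be the Taylor term of $h$ of degree $j$, and $U=\{|x-\frac32e_1|<\frac12,\ x_n>0\}$. There is $c>0$ such that $\int_U|P-\cD W|^2dx\ge c$ for all $W\in H^1(U)$ with $W_n=0$ on $x_n=0$.
\end{lemma}

\begin{proof}
The conformal Korn inequality $\|W\|_{H^1}\le C(\|\cD W\|_{L^2}+\|W\|_{L^2})$ holds on $U$ \cite{Da}. So $\cD$ has closed range on this space of fields, and if the lemma fails, then $P=\cD W$ for one of them. For $n\ge3$ the third derivatives of $W$ are linear combinations of second derivatives of $\cD W$. Hence $W$ is a polynomial, and we may keep only its part of degree $j+1$.

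The map $x\mapsto x-W(x)$ preserves the boundary and pulls $g$ back to $(1-\frac2n\dv W)\delta_{ik}+O(|x|^{j+1})$. A further change $(x',x_n)\mapsto(x'+x_n\chi(x'),x_n)$, with $\chi=O(|x'|^{j+1})$, restores $g_{an}=0$ on the boundary. Dividing by $(\det g)^{1/n}$, we get an adapted chart with $h=O(|x|^{j+1})$. This contradicts the choice of $j$.
\end{proof}

The Sobolev and trace inequalities show that, for a sufficiently small ball $O$ about any point of $M$,
\begin{equation}\label{e:garding}
E_g(u)\ge c\|u\|_{H^1}^2-C\int_{M\setminus O}u^2.
\end{equation}

\begin{lemma}\label{l:green}
Suppose that $j=d+1$, and let $\mu=d+\frac34$. There is a smooth positive function $G$ on $M\setminus\{p\}$ such that $\mathcal B_gG=0$, $L_gG\le0$ with equality near $p$, and
$$G=|x|^{2-n}(1+\omega),\qquad\de^l\omega=O(|x|^{\mu-l}).$$
Moreover, $\hat g=G^{\frac4{n-2}}g$ has positive mass in the coordinates $y=x/|x|^2$.
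\end{lemma}

\begin{proof}
Note that $\frac{n-2}2<\mu<d+1\le n-2$, and that $L_g|x|^{2-n}=O(|x|^{d+1-n})$, $\mathcal B_g|x|^{2-n}=O(|x|^{d+2-n})$. If $E_g$ is positive definite, let $G$ be the Green's function with pole $p$. Its expansion follows from the usual bound $C\operatorname{dist}^{2-n}$ for the Green's kernel and from Schauder estimates. The mass is positive by (D). Indeed, if $\hat g$ were the flat half-space, Liouville's theorem would show that $M$ is conformal to $B^n$.

Otherwise, use (\ref{e:garding}) to choose a smooth $\Pi\ge0$, vanishing near $p$, such that $E_g(u)+\int\Pi u^2$ is positive definite. The Green's function $G_0$ of $(L_g+\Pi,\mathcal B_g)$ has the same expansion. For some $t_0\in[0,1)$, the first eigenvalue of $(L_g+t_0\Pi,\mathcal B_g)$ is zero; let $\zeta>0$ be an eigenfunction. Take $G=G_0+t\zeta$ with $t$ large. The added term increases the mass by $2m|S^m|\zeta(p)t$, so the mass is positive.
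\end{proof}

\begin{prop}\label{p:main}
There are $c>0$, positive numbers $\sigma=\sigma(\ep)\to0$, and continuous affine maps $\theta\mapsto u_\ep[\theta]$ from $C^1(\Omega)$ to $H^1(M)$ with the following properties.

(i) As $\ep\to0$, $(E_g,\cV_g,\cA_g)(u_\ep[\theta])\to(E_{\bar g},\cV_{\bar g},\cA_{\bar g})(1+\theta)$, uniformly for $\theta$ in bounded sets.

(ii) As $\ep+\|\theta\|_{C^1}\to0$,
\begin{align*}
I_g(u_\ep[\theta])&\le I_{\bar g}(1+\theta)-c\sigma^2+o(\|\theta\|_{C^1}^2),\\
(\cV_g,\cA_g)(u_\ep[\theta])&=(|\Omega|,|\de\Omega|)+\ell(0,\theta)+o(\sigma+\|\theta\|_{C^1}).
\end{align*}

(iii) Outside a ball which shrinks to $p$, the function $u_\ep[\theta]$ is zero if $j\le d$, and equals $(1+\theta(o))\ep^{\frac{n-2}2}G$ if $j=d+1$.
\end{prop}

\begin{proof}
Put $\delta=|\log\ep|^{-1/n}$ and $\lambda=\ep/\delta$. Let $\eta_\delta(x)=\eta(|x|/\delta)$, where $\eta$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On $\Rn$ set $h_\ep=\eta_{2\delta}h$ and $g_\ep=e^{h_\ep}$. Identify $\Rn$ with $\Omega\setminus\{o\}$ by means of $v_\ep$. Then $h_\ep$ is normalized and $v_\ep^{\frac4{n-2}}g_\ep=g_{h_\ep}$. On $\Omega$,
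\begin{equation}\label{e:h}
|h_\ep|+\rho|\nabla h_\ep|\le C(\ep/\rho)^j,\qquad h_\ep=0\ \text{ for }\rho\le\lambda/C.
\end{equation}
In particular $\|h_\ep\|_{L^\infty}+\|\nabla h_\ep\|_{L^n}\le C\delta^j\to0$. Below, $\theta$ stays in a bounded set.

\emph{Case 1: $j\le d$.} Here $n\ge4$. Define
$$\sigma^2=\ep^{2j}\int_\lambda^1t^{n-3-2j}\,dt.$$
Since $2j\le n-2$, we have $\sigma^2\ge c\ep^{n-2}|\log\ep|$, and so $\lambda^{n-2}=o(\sigma^2)$. Let $\psi$ be the correction for $h_\ep$ from Lemma~\ref{l:psi}. By (\ref{e:h}), which also gives $|\nabla h_\ep|\le C\lambda\rho^{-2}$,
$$\|h_\ep\|_{H^1}+\|\psi\|_{H^1}\le C\sigma,\qquad\|\psi\|_{W^{1,m}}\le C\lambda^{1/m}.$$
Define $u_\ep[\theta]$ and $e$ by
$$u_\ep[\theta]=\eta_\delta v_\ep(1+\theta+\psi)=v_\ep(1+\theta+\psi+e).$$
The function $1-\eta_\delta$ is supported in $\{\rho\le C\lambda\}$ and has gradient at most $C/\lambda$. H\"older's inequality and the embedding $W^{1,m}\subset L^{nm}$ give $\|e\|_{H^1}\le C\lambda^{\frac{n-2}2}=o(\sigma)$. Since $g=g_\ep$ on the support of $\eta_\delta$, our functionals take the same values at $(g,u_\ep[\theta])$ and at $(g_{h_\ep},1+\theta+\psi+e)$. So (i) follows from (\ref{e:first}).

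Consider the disjoint sets $tU$, where $t=2^l\ep$ and $C_0\ep\le t\le\delta$. For a large fixed $C_0$ they lie in $\Omega'$. On $tU$ we have $h_\ep=P+O(t^{j+1})$ and $\rho^{-2}dV_{\bar g}\simeq\ep^{n-2}t^{2-2n}dx$. By Lemma~\ref{l:korn} and scaling, $\int_{tU}|h_\ep-\cD W|^2dx\ge ct^{2j+n}$ for small $\ep$ and every $W$ tangent to the boundary. Proposition~\ref{p:coer} therefore gives
$$q(h_\ep,\psi)\le-c\ep^{n-2}\sum_tt^{2j+2-n}\le-c\sigma^2.$$
Together with (\ref{e:psi}), $\ell(h_\ep,\psi)=0$ and Proposition~\ref{p:exp}, this proves (ii).

\emph{Case 2: $j=d+1$.} Put $\sigma=\ep^{\frac{n-2}2}$, $z=\sigma^{-1}|x|^{n-2}v_\ep(1+\theta)$ and $z_\infty=1+\theta(o)$. For $|x|\ge\delta$ we have $|z-z_\infty|+|x||\de z|\le C\ep/|x|$. Let
$$\tilde z=\eta_\delta z+(1-\eta_\delta)z_\infty,\qquad G_\ep=|x|^{2-n}(1+\eta_{2\delta}\omega).$$
Define $u_\ep[\theta]=\sigma G\tilde z$ on $M$, and $u'=\sigma G_\ep\tilde z$ on $\Rn$. Then $u'=v_\ep(1+\theta+e)$ with
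$$e=(1+\theta)\eta_{2\delta}\omega+(1-\eta_\delta)(z_\infty-z)\sigma G_\ep/v_\ep.$$
For functions and endomorphism fields,
$$\|\varphi\|^2_{H^1(\Omega)}\le C\sigma^2\int_{\Rn}|x|^{4-2n}\big(|\de\varphi|^2+|x|^{-2}|\varphi|^2\big)dx.$$
Hence $\|h_\ep\|_{H^1}^2+\|e\|_{H^1}^2\le C\sigma^2\delta^{2\mu+2-n}+C\lambda^n=o(\sigma^2)$. By (\ref{e:first}) and Proposition~\ref{p:exp}, the pair $(g_\ep,u')$ satisfies (i), and it satisfies (ii) with $o(\sigma^2)$ in place of $-c\sigma^2$.

We compare this pair with $(g,u_\ep[\theta])$. They agree for $|x|\le2\delta$, and elsewhere $\tilde z=z_\infty$. So their volumes and areas differ by $O(\lambda^{n-1})=o(\sigma^2)$. For the energies, integrate by parts in the two exterior regions. The terms on $|x|=2\delta$ cancel, and
$$E_g(u_\ep[\theta])-E_{g_\ep}(u')=\sigma^2z_\infty^2\Big(\int_{M\setminus\{p\}}GL_gG-\int R_{\hat g_\ep}-2\int_{y_n=0}H_{\hat g_\ep}\Big).$$
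Here $\hat g_\ep=G_\ep^{\frac4{n-2}}g_\ep$, and the last two integrals are taken over $|y|\le\frac1{2\delta}$. This metric is Euclidean for $|y|\le\frac1{4\delta}$ and equals $\hat g$ for $|y|\ge\frac1{2\delta}$. Its components $(\hat g_\ep)_{an}$ vanish on $y_n=0$, and
\begin{align*}
R_{\hat g_\ep}&=\sum_{i,k}\de_i\big(\de_k(\hat g_\ep)_{ik}-\de_i(\hat g_\ep)_{kk}\big)+O(|y|^{-2\mu-2}),\\
2H_{\hat g_\ep}&=-\sum_a\de_n(\hat g_\ep)_{aa}+O(|y|^{-2\mu-1}).
\end{align*}
By the divergence theorem, $\int R_{\hat g_\ep}+2\int H_{\hat g_\ep}$ is the mass integral of $\hat g$ at radius $\frac1{2\delta}$, up to $O(\delta^{2\mu+2-n})$. It therefore tends to $\mathfrak m(\hat g)>0$. Since $L_gG\le0$, we obtain (i) and (ii). In both cases (iii) holds by construction.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{t:1}]
\emph{Step 1: the inequality.} Choose $\Omega$ as in (A). Let $\theta=a_1+a_2\varphi$, where $\varphi\ge0$ is smooth, nonzero and supported in the interior of $\Omega$. The linear map $(a_1,a_2)\mapsto\ell(0,\theta)$ is invertible. By Proposition~\ref{p:main}(ii) and Brouwer's theorem, there are $a_1,a_2=o(\sigma)$ such that $U_\ep=|u_\ep[\theta]|$ has volume $V$ and area $A$. Since $I_{\bar g}(1+\theta)=S+o(\sigma^2)$, we get $I_g(U_\ep)<S$ for small $\ep$. This says that $E_g(U_\ep)<\cY(B^n;V,A)$.

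We record what we need for the existence of a minimizer. For all $V'>0$ and $A'\ge0$, there are functions $U_\ep\ge0$ of volume $V'$ and area $A'$ which tend weakly to zero in $H^1$ and satisfy one of the following.
\begin{enumerate}
\item[(a)] $E_g(U_\ep)<\cY(B^n;V',A')$, and the supports shrink to a point $p$.
\item[(b)] $E_g(U_\ep)\le\cY(B^n;V',A')+C\ep^{n-2}$, and $\ep^{-\frac{n-2}2}U_\ep$ converges locally uniformly away from a point $p$ to a function not in $L^{\frac{2n}{n-2}}$.
\end{enumerate}
For $A'>0$ we have just proved this. For $A'=0$, (b) holds for Aubin's test functions, with a fixed cutoff, in conformal normal coordinates at an interior point \cite{LP}. If $n\ge6$, one chooses a point where the Weyl tensor is nonzero, or a flat chart if there is no such point.

\emph{Step 2: minimizing sequences.} We use concentration-compactness; a related problem on Euclidean domains is treated in \cite{MNT}. Let $u_i\ge0$ be a minimizing sequence. It is bounded by (\ref{e:garding}), so we may assume $u_i\rightharpoonup u$. Put $V'=V-\cV_g(u)$ and $A'=A-\cA_g(u)$. By the Brezis--Lieb lemma, $w_i=u_i-u$ has volume and area tending to $V'$ and $A'$. Also $E_g(u_i)=E_g(u)+c_n\int|\nabla w_i|^2+o(1)$. The trace theorem for $W^{1,1}$ gives
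\begin{equation}\label{e:trace}
\cA_g(w)\le C\|w\|_{H^1}\cV_g(w)^{1/2}.
\end{equation}
So if $V'=0$, then $A'=0$ and $u$ is a minimizer. The two constraints have independent differentials. Hence $u$ solves (\ref{e:pde}) for some real $K,\kappa$, and it is smooth and positive by (B).

Suppose that $V'>0$. Pass to a weak limit of the measures on $M$ given by the sum of the gradient, volume and area densities of $w_i$. Choose finitely many cutoff functions with disjoint supports in almost Euclidean charts, whose sum is $1$ outside a compact set of arbitrarily small limit measure. Multiply $w_i$ by them and place the pieces disjointly in $\Rn$. The continuity in (A) then gives
\begin{equation}\label{e:split}
\cY(M;V,A)\ge E_g(u)+\cY(B^n;V',A').
\end{equation}
By Step 1, $u\ne0$.

\emph{Step 3: we rule out $V'>0$.} Suppose that functions $z_\ep$ have a nonzero weak limit $z$ in $H^1$, and that their volumes and areas tend to $V$ and $A$. Then, for small $\ep$,
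\begin{equation}\label{e:fix}
\cY(M;V,A)\le E_g(z_\ep)+C|\cV_g(z_\ep)-V|+C|\cA_g(z_\ep)-A|.
\end{equation}
To see this, multiply $z_\ep$ by $e^{a_1+a_2\varphi}$, where $\varphi\ge0$ is smooth, supported in the interior, and $\varphi z\ne0$. Choose $a_1$ to correct the area and then $a_2$ to correct the volume. The derivative of the volume in $a_2$ is bounded below by Fatou's lemma.

Let $U_\ep$ be the functions of Step 1 for $(V',A')$. If $z$ has the same volume and area as $u$, then (\ref{e:fix}) for $z+U_\ep$, together with (\ref{e:split}), gives $E_g(z)\ge E_g(u)$. So $u$ solves a Yamabe equation in the interior, and is positive there.

Now let $w_\ep=\min(u,U_\ep)$. By dominated convergence its volume and area tend to zero. By the Sobolev and trace inequalities they are therefore $o(\|w_\ep\|_{H^1}^2)$. Applying (\ref{e:fix}) to $\max(u,U_\ep)$ gives
$$\cY(M;V,A)\le E_g(u)+E_g(U_\ep)-E_g(w_\ep)+o(\|w_\ep\|_{H^1}^2).$$
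By (\ref{e:split}), and (\ref{e:garding}) with $O$ centered at $p$,
$$c\|w_\ep\|_{H^1}^2\le E_g(U_\ep)-\cY(B^n;V',A')+C\int_{M\setminus O}U_\ep^2.$$
In case (a) the right side is negative for small $\ep$, which is impossible. In case (b) it follows that $\ep^{-\frac{n-2}2}w_\ep$ is bounded in $L^{\frac{2n}{n-2}}$. As $u>0$, this family has the same limit almost everywhere as $\ep^{-\frac{n-2}2}U_\ep$. This contradicts Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
If $M$ is conformal to $B^n$, take $\tilde g=\bar g$. Assume that it is not. For $K=0$, use Theorem~\ref{t:1} and (C).

Let $K>0$, and let $u$ be the minimizer in Theorem~\ref{t:1} for $(|\Omega|,|\de\Omega|)$. Then $I_g(tu)=I_{\bar g}(t)-ct^2$ with $c>0$. The function $t^{-1}\frac d{dt}I_{\bar g}(t)$ is a concave quadratic in $t^{\frac2{n-2}}$, positive at $0$ and zero at $1$. So $\max_tI_{\bar g}(t)=S$. Hence $\max_tI_g(tu)<S$, and (C) applies.

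Let $K<0$. By scaling we may assume $K=-1$ and $\kappa>1$. Dilations of the Poincar\'e model give radial functions $\theta_t$, $t>0$, such that $(1+\theta_t)^{\frac4{n-2}}\bar g$ is the hyperbolic ball of radius $t$. We have $\theta_{r_0}=0$, and $\theta_t\to\theta_0=-1$ in $C^1$ as $t\to0$. Differentiating $F$ along these balls gives
$$\frac d{dt}I_{\bar g}(1+\theta_t)=2m(m-1)|S^m|\sinh^mt\,\coth t\,(\coth t-\kappa).$$
Thus $I_{\bar g}(1+\theta_t)$ has a unique maximum $S$ at $r_0$, which is nondegenerate, and it is negative at some $t_1>r_0$.

For small $\ep$ we have $I_g(u_\ep[\theta_t])<S$ on $[0,t_1]$. This follows from Proposition~\ref{p:main}(ii) in a fixed neighborhood of $r_0$, and from (i) elsewhere. By (i), the value at $t_1$ is negative, and $u_\ep[\theta_0]\to0$ in $H^1$. Join $0$ to $u_\ep[\theta_0]$ by a segment. Proposition~\ref{p:mp} below completes the proof.
\end{proof}

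\section*{Appendix: A mountain pass theorem for $K<0$}

\begin{prop}\label{p:mp}
Let $K=-1$, $\kappa>1$ and $\cQ(M)>0$. Suppose that $I_g<S$ along a continuous path in $H^1(M)$ from $0$ to a point where $I_g<0$. Then (\ref{e:pde}) has a positive solution.
\end{prop}

\begin{proof}
Replace the path by its absolute value, and replace $|u|$ by $u_+$ in $\cV$ and $\cA$. We omit the subscript $g$. The functional $I$ is $C^2$, and it is uniformly convex on the functions with a given trace $\varphi\in H^{1/2}(\de M)$. By the implicit function theorem, its minimum $\tilde I(\varphi)$ over these functions is $C^1$ in $\varphi$. Moreover $\tilde I(0)=0$ and $\tilde I(\varphi)\ge c\|\varphi\|^2-C\|\varphi\|^{\frac{2m}{n-2}}$.

The mountain pass lemma gives a Palais--Smale sequence for $\tilde I$ at a level $c_*\in(0,S)$. The corresponding minimizers $u_i$ satisfy $I(u_i)\to c_*$ and $I'(u_i)\to0$, and they solve
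\begin{equation}\label{e:int}
L_gu+nm\,u_+^{\frac{n+2}{n-2}}=0
\end{equation}
exactly in the interior.

\emph{An inequality for solutions of (\ref{e:int}).} Let $t$ be a smooth function, positive in the interior, with $|\nabla t|\le1$ and $t=\operatorname{dist}(\cdot,\de M)$ near $\de M$. Put $w=u_+^{\frac2{n-2}}$. The Keller--Osserman estimate gives $tw\le C$, with $C$ independent of $u$. So $tw^{n/2}\in H^1_0(M)$. Testing (\ref{e:int}) with it and dividing by $m$, we find
$$\int_{\{u>0\}}\Big(nt\,w^{n-3}(|\nabla w|^2+w^4)+\tfrac2m\langle\nabla w^m,\nabla t\rangle+\tfrac1mR_gtw^m\Big)=0.$$
We have
$$w^{n-3}(|\nabla w|^2+w^4)\ge w^{n-3}|\nabla w+w^2\nabla t|^2-\tfrac2n\langle\nabla w^n,\nabla t\rangle.$$
Since $|\nabla t|^2+t\Delta t=1+O(t)$ and $tw\le C$, integration by parts gives
\begin{equation}\label{e:parts}
\begin{split}
-\int_Mt\langle\nabla w^n,\nabla t\rangle&=\cV(u)+O\Big(\int_Mw^m\Big),\\
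-\int_M\langle\nabla w^m,\nabla t\rangle&=\cA(u)+O\Big(\int_Mw^m\Big).
\end{split}
\end{equation}
With $\mathcal P(u)=nm\int_{\{u>0\}}t\,w^{n-3}|\nabla w+w^2\nabla t|^2$, we conclude that
\begin{equation}\label{e:iso}
2\cA(u)-2m\cV(u)\ge\mathcal P(u)-C\int_Mw^m.
\end{equation}
As $I(u)-\frac12I'(u)u=2\kappa\cA(u)-2m\cV(u)$, this implies
\begin{equation}\label{e:low}
I(u)-\tfrac12I'(u)u\ge2(\kappa-1)\cA(u)+\mathcal P(u)-C\int_Mw^m.
\end{equation}
For $v_\ep$ on $\Rn$, with $t=x_n$, each step is an equality without error terms. Hence
\begin{equation}\label{e:S}
S=2(\kappa-1)\cA(v_\ep)+\mathcal P(v_\ep).
\end{equation}

\emph{Boundedness.} Since $\int_Mw^m\le C\cV(u)^{m/n}$, inequality (\ref{e:iso}) gives $\cV(u_i)\le C\cA(u_i)+C$. Then (\ref{e:low}) gives $\cA(u_i)\le C+o(\|u_i\|_{H^1})$. As $E\le I+C\cA$, the sequence is bounded in $H^1$. A weak limit is a critical point of $I$, and testing with its negative part shows that it is nonnegative. If it is nonzero, we are done by (B).

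\emph{The weak limit is not zero.} Suppose that $u_i\rightharpoonup0$. Then $\int_Mw_i^m\to0$, and $u_i\to0$ locally uniformly in the interior by (\ref{e:int}). Since $2\kappa\cA(u_i)-2m\cV(u_i)\to c_*>0$, inequality (\ref{e:trace}) shows that $\liminf\cV(u_i)>0$. On the other hand, (\ref{e:parts}) gives
$$\cV(u_i)\le C\sup(tw_i)\int_Mw_i^{n/2}|\nabla u_i|+o(1)\le C\sup(tw_i)+o(1).$$
So there are points $x_i$ with $t(x_i)w_i(x_i)\ge c$, and necessarily $t_i=t(x_i)\to0$.

In Fermi coordinates at the boundary point nearest to $x_i$, consider $t_i^{\frac{n-2}2}u_i(t_ix)$. A subsequence converges weakly in $H^1_{\rm loc}(\Rn)$, and in $C^1_{\rm loc}(\{x_n>0\})$, to a critical point $v$ of $I$ on $\Rn$ with $\nabla v\in L^2$, $v\in L^{\frac{2n}{n-2}}$ and $v(e_n)>0$. As before $v\ge0$, so by (B) it is a translate of some $v_\ep$. The quantities $\cA$ and $\mathcal P$ are scale invariant and have nonnegative integrands. Fatou's lemma, (\ref{e:low}) and (\ref{e:S}) give $c_*\ge S$, a contradiction.
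\end{proof}

\end{document}
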